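# Isogeny and endomorphism estimates independent of the field of definition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be an abelian variety over $\overline{\mathbb Q}$. We bound the discriminant of $\operatorname{End}A$ in terms of the dimension and the Faltings height alone, and we prove a similar bound for minimal isogeny degrees. It follows that there are only finitely many CM abelian varieties of given dimension and bounded height. This was known under the Colmez and Artin conjectures. It also follows that a geometric isogeny class has only finitely many members of bounded height. This conjecture of Mocz was known under the Mumford–Tate conjecture.

## 1. Introduction

Fix $\overline{\mathbb Q}\subset\mathbb C$. Homomorphisms of abelian varieties are taken over $\overline{\mathbb Q}$. Let $h_F$ be the stable Faltings height, and put
$$h^+(A)=\max(1,h_F(A)),\qquad \Lambda(A)=H_1(A(\mathbb C),\mathbb Z).$$
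For a $\mathbb Z$-basis $(\alpha_i)$ of $\operatorname{End}A$, put
$$\operatorname{disc}(A)=\bigl|\det\bigl(\operatorname{tr}(\alpha_i\alpha_j\mid\Lambda(A))\bigr)\bigr|.$$
This is a positive integer.

### Previous results

*CM abelian varieties.* Colmez [Co] bounded CM Faltings heights below by logarithms of conductors, assuming his conjectural height formula and Artin's holomorphy conjecture. Under the same two conjectures, Mocz [Mo] proved that only finitely many CM abelian varieties have given dimension and bounded height. The averaged Colmez formula [AGHM, YZ] does not give this, because it bounds from below only the average over CM types.

*Isogeny classes.* Mocz conjectured that a $\overline{\mathbb Q}$-isogeny class has only finitely many members of bounded height. This is known for elliptic curves [NT, SU] and for CM abelian varieties [Mo]. Kisin and Mocz [KM] proved it for abelian varieties satisfying the Mumford–Tate conjecture. Lin [Li] gives a conditional extension to motives.

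*General estimates.* Masser and Wüstholz [MW1, MW2], and Gaudron and Rémond [GR1, GR2], bound discriminants and minimal isogeny degrees polynomially in the height and the degree of a field of definition. In both problems above, that degree is not bounded in advance.

### New results

We remove the dependence on the field.

**Theorem 1.** For each $g$ there is a constant $C$ such that the following hold for all abelian varieties $A,A'$ of dimension $g$ over $\overline{\mathbb Q}$.

(a) $\log\operatorname{disc}(A)\le C\,h^+(A)$.

(b) If $A$ and $A'$ are isogenous, there is an isogeny $\varphi:A\to A'$ with
$$\log\deg\varphi\le C\max(h^+(A),h^+(A')).$$

Both bounds are optimal up to the value of $C$. Indeed, $E_j=\mathbb C/(\mathbb Z+ji\mathbb Z)$ has height at most $h_F(E_1)+\frac12\log j$ and discriminant $4j^2$, and every isogeny $E_1\to E_j$ has degree at least $j$.

The two problems above are settled unconditionally, in quantitative form. The constants $c,C>0$ below depend only on $g$.

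**Corollary 2 (Mocz's conjecture).** For $H\ge1$, an isogeny class of dimension $g$ contains at most $e^{CH}$ isomorphism classes with $h_F\le H$.

**Corollary 3 (CM Northcott property).** For $H\ge1$, there are at most $e^{CH}$ isomorphism classes of CM abelian varieties of dimension $g$ with $h_F\le H$. If $A$ is simple of dimension $g$, with CM by any order in a field $E$ of discriminant $d_E$, then
$$h_F(A)\ge c\log|d_E|-C.$$

All of these follow from one statement.

**Theorem 4.** Let $A/\overline{\mathbb Q}$ be principally polarized of dimension $g$. There is a principally polarized abelian variety $A_0$ over a number field $K_0$ with
$$\log[K_0:\mathbb Q]\le C\,h^+(A),\qquad h^+(A_0)\le C\,h^+(A),$$
and an isomorphism $\Lambda(A)\cong\Lambda(A_0)$ carrying $\operatorname{End}A$ onto $\operatorname{End}A_0$.

We do not compute the constants.

### Method

Our height comparison resembles a device in Zhao's proof of [Zh, Theorem 4.1]. He compares two CM heights by placing two integral structures on one line of differentials, one from a submodule and one from a quotient. Their index is then computed prime by prime.

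We consider
$$B(A,\beta)=(A\times A)/\{(a,\beta a):a\in A[p]\},$$
where $\beta$ is any endomorphism of the group $A[p](\overline{\mathbb Q})$. This variety is an extension of $A$ by $A$. Its Hodge line carries the Néron lattice, and also the lattice supplied by the subvariety and the quotient. Their index measures $h_F(B(A,\beta))-2h_F(A)$.

This difference is zero if $\beta$ comes from $\operatorname{End}A$. If that endomorphism does not persist in a family through $A$, the average difference over the monodromy orbit of $\beta$ is at least $c\log p$ for suitable $p$ (§4). An interpolation argument shows that this disparity cannot occur at a sufficiently generic point of small height (§§3, 6). Descending through subvarieties of the moduli space then gives Theorem 4.

No theorem of [Zh] is used as an input. Averaging Faltings' isogeny formula over an orbit by means of Hodge–Tate theory is an idea of Kisin and Mocz, who use Galois orbits. Using geometric monodromy instead is what avoids the Mumford–Tate conjecture. Quotients by graphs go back to the work of Tate, Zarhin and Faltings. Our final specialization is in the spirit of Masser [Ma].

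## 2. Conventions and quoted results

We write $h$ for the absolute logarithmic Weil height. Outside §3, constants in $\ll$ and $\asymp$ depend only on $g$ and on choices made once for each $g$.

**(F) Faltings heights** [Fa, FC, Ra]. The height $h_F$ is additive on products, invariant under duality and Galois conjugation, and bounded below in terms of the dimension.

Let $\varphi:A\to B$ be an isogeny of semistable abelian varieties over a number field $K$. Let $\mathcal K$ be its kernel on connected Néron models, and let $\omega_{\mathcal K}$ be the module of invariant differentials. Then
$$h_F(B)=h_F(A)+\tfrac12\log\deg\varphi-\frac{\log\#\omega_{\mathcal K}}{[K:\mathbb Q]}.\tag{1}$$

Fix a locally closed projective embedding of a moduli space of principally polarized abelian varieties, either coarse or with level structure. Its algebraic points $z$ satisfy
$$h^+(A_z)\asymp1+h(z).\tag{2}$$

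We also use Zarhin's trick: over any field, $(A\times A^\vee)^4$ admits a principal polarization.

**(MW) Estimates over number fields** [MW1, MW2, GR1, GR2]. Let $A,A'$ have dimension $g$ and be defined over a number field $K$. Put $D=\max(2,[K:\mathbb Q],h^+(A))$.

* If $A$ is principally polarized, then $\log\operatorname{disc}(A)\ll\log D$.
* If $A,A'$ are isogenous over $\overline{\mathbb Q}$, some isogeny $\varphi:A\to A'$ has $\log\deg\varphi\ll\log D$. This needs no hypothesis on polarizations [GR1, Theorem 1.4].

**(D) Hodge theory** [De1, §4]. Consider a tensor construction on the rational homology of an abelian scheme over a smooth connected complex variety. Its monodromy representation is semisimple. The invariants form a sub-Hodge structure that is independent of the base point. In particular, an invariant class that is a Hodge class at one point is a Hodge class everywhere.

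**(B) Hodge classes are de Rham** [De2, Bl]. A Hodge class in a tensor construction on the homology of $A/\overline{\mathbb Q}$ has $p$-adic realization fixed by an open subgroup of the Galois group. For every embedding $\overline{\mathbb Q}\to\overline{\mathbb Q}_p$, the comparison isomorphism matches its $p$-adic and de Rham realizations.

Apply this to a projector onto a rational sub-Hodge structure $U$. It shows that, at every place above $p$, the Hodge–Tate multiplicities of $U\otimes\mathbb Q_p$ are the Hodge numbers of $U$.

**(G) Group schemes** [Far1, Far2]. Let $p$ be odd, let $\mathcal O=\mathcal O_{\mathbb C_p}$ have maximal ideal $\mathfrak m$, and normalize $v(p)=1$. A finitely presented torsion module $\bigoplus\mathcal O/a_i$ has *length* $\sum v(a_i)$, and length is additive.

For a finite flat commutative group scheme $G/\mathcal O$ of order $p^r$, let $\deg G$ be the length of $\omega_G$. Then $\deg G+\deg G^\vee=r$. If $G\to G'$ is an isomorphism on generic fibres, then $\deg G\le\deg G'$.

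There is a functorial Hodge–Tate map $G(\mathcal O)\to\omega_{G^\vee}$. For a $p$-divisible group $\mathcal G/\mathcal O$, the cokernel of the resulting map
$$T_p\mathcal G\otimes\mathcal O\to\omega_{\mathcal G^\vee}$$
is killed by $p^{1/(p-1)}$.

**Lattices.** Let $A$ be principally polarized, let $\Lambda=\Lambda(A)$, and let $\dagger$ denote the symplectic adjoint. The unimodular form $\langle a,b\rangle=\operatorname{tr}(ab^\dagger)$ polarizes the weight zero Hodge structure $\operatorname{End}\Lambda$. It induces an integral polarization on $\operatorname{End}(\operatorname{End}\Lambda)$. We write $\|\cdot\|$ for the associated Hodge norms, which are Hilbert–Schmidt norms.

Let $N$ be a subgroup of either lattice such that $N_{\mathbb Q}$ is a sub-Hodge structure. Write $\operatorname{disc}N$ for the absolute value of its Gram determinant under the polarization. The Weil operator acts on $N_{\mathbb R}$ with determinant $\pm1$, so
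$$\operatorname{covol}(N)^2=\operatorname{disc}N\in\mathbb Z_{\ge1}.\tag{3}$$
For $N=\operatorname{End}A$ this number equals $\operatorname{disc}(A)$, because $\dagger$ preserves $\operatorname{End}A$.

## 3. Heights in generic fibres

Call $u\in\overline{\mathbb Q}^d$ **$L$-generic** if no nonzero polynomial in $\mathbb Q[t_1,\dots,t_d]$ of degree at most $L$ vanishes at $u$.

The next proposition is an elementary quantitative relative of Zhang's inequality between height and essential minimum [Z]. Its constant does not depend on the cover.

**Proposition 5.** Let $d,n,k\ge1$ be integers. Let $\Omega\subset\mathbb A^d_{\mathbb Q}$ be open and nonempty. Let $\pi:Y\to\Omega$ be finite étale of degree $m$, with $Y$ connected as a $\mathbb Q$-scheme. Let $\psi:Y\to\mathbb P^n_{\mathbb Q}$ be a morphism such that
$$h(\psi(z))-k\,h(\pi(z))\quad\text{is bounded above on }Y(\overline{\mathbb Q}).\tag{4}$$
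If $u,u'\in\Omega(\overline{\mathbb Q})$ are $2(k+1)^2m^2$-generic and $\pi(y)=u$, then
$$\frac1m\sum_{\pi(y')=u'}h(\psi(y'))\le C(d,n,k)\bigl(1+h(u)+h(u')+h(\psi(y))\bigr).$$

*Proof.* In this proof, constants in $\ll$ depend only on $d,n,k$. The scheme $Y$ is integral and normal. Number the coordinates so that $\psi_0$ is not identically zero, and put $\phi_j=\psi_j/\psi_0$.

Fix $\phi=\phi_j$. Let
$$P(t,T)=\sum_{i=0}^r a_i(t)T^i\in\mathbb Z[t_1,\dots,t_d,T],\qquad a_r\ne0,$$
be the primitive irreducible polynomial with $P(t,\phi)=0$. Then $r$ divides $m$, and the characteristic polynomial of $\phi$ over $\mathbb Q(t)$ is $(P/a_r)^{m/r}$.

*Step 1: the degree of $P$.* For $w$ in a dense open subset of $\Omega$, the roots of $P(w,T)$ are values of $\phi$ on $\pi^{-1}(w)$. By (4),
$$h([a_0(w):\dots:a_r(w)])\le kr\,h(w)+O(1),$$
where $O(1)$ is independent of $w$. On a general rational line, the $a_i$ keep their degrees and have no common zero. On that line the left side is $(\max_i\deg a_i)h(w)+O(1)$. Hence $\deg a_i\le kr$, and
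$$D:=\deg P\le(k+1)r.$$

Genericity now shows that $a_r$ does not vanish at $u$ or $u'$. So $\phi$ is integral over the local rings at these points. By normality it is regular on both fibres. This holds for all $j$, so $\psi=[1:\phi_1:\dots:\phi_n]$ on these fibres. Moreover,
$$\prod_{\pi(y')=u'}(T-\phi(y'))=\bigl(P(u',T)/a_r(u')\bigr)^{m/r}.\tag{5}$$

*Step 2: the height of $P$.* Put $w=(u,\phi(y))$, so that $h(w)\le h(u)+h(\psi(y))$. The space $\mathbb Q[t,T]_{\le2D}$ has dimension $\nu=\binom{2D+d+1}{d+1}$. Let $I$ be the subspace of polynomials vanishing at $w$.

If $Q\in I$ were not divisible by $P$, then $\operatorname{Res}_T(P,Q)$ would be a nonzero polynomial of degree at most $2D^2$ vanishing at $u$. This contradicts genericity. Therefore
$$I=P\cdot\mathbb Q[t,T]_{\le D},\qquad\dim I\ge2^{-d-1}\nu.$$

The space $I\otimes\overline{\mathbb Q}$ is cut out by evaluation at the conjugates of $w$. At most $\nu$ of these linear forms suffice. Each has Euclidean height at most $2Dh(w)+\log\nu$. Duality for heights of subspaces and Hadamard's inequality [BG, §2.8] give
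$$\log\operatorname{covol}(I\cap\mathbb Z^\nu)\le\nu\,(2Dh(w)+\log\nu).$$
By Minkowski's theorem, $I$ contains a nonzero integer polynomial $Q$ with $\log|Q|\ll D(1+h(w))$. Here $|Q|$ is the largest absolute value of a coefficient. Since $P$ divides $Q$ in $\mathbb Z[t,T]$, Gelfond's inequality [BG, §1.6] gives
$$\log|P|\ll D(1+h(w)).$$

*Step 3: specialization.* The sum of the heights of the $r$ roots of $P(u',T)$ is
$$\ll\log|P|+D(1+h(u')).$$
Divide by $r$ and use (5). The average of $h(\phi(y'))$ is then $\ll1+h(w)+h(u')$. Finally, $h(\psi(y'))\le\sum_jh(\phi_j(y'))$. ∎

## 4. Quotients by graphs

If $\beta$ is induced by $\alpha\in\operatorname{End}A$, then its graph is the kernel of the isogeny $(a,b)\mapsto(pa,b-\alpha a)$. Hence
$$B(A,\alpha\bmod p)\cong A^2.\tag{6}$$

**Proposition 6.** Let $A/\overline{\mathbb Q}$ be principally polarized of dimension $g$, and put $\Lambda=\Lambda(A)$. Let $N\subset\operatorname{End}\Lambda$ be a subgroup such that $N_{\mathbb Q}$ is a sub-Hodge structure that is not purely of type $(0,0)$. Let $p\ge2g+3$ be a prime not dividing $\operatorname{disc}N$.

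Let $\Sigma\subset\operatorname{End}(\Lambda/p\Lambda)$ be an orbit under conjugation by a subgroup $\overline\Gamma\subset\mathrm{GL}(\Lambda/p\Lambda)$. Suppose that $\Sigma$ spans the image of $N$. Then
$$\frac1{\#\Sigma}\sum_{\beta\in\Sigma}h_F(B(A,\beta))\ge2h_F(A)+\frac{\log p}{8g^2}.$$

*Proof.* Choose a number field $K$ over which $A$ is defined and semistable and all points of $A[p]$ are rational. Let $\mathcal K_\beta$ be the kernel of $A^2\to B(A,\beta)$ on connected Néron models. For $\iota:K\to\overline{\mathbb Q}_p$, put
$$\delta_\iota(\beta)=g-\operatorname{length}(\omega_{\mathcal K_\beta}\otimes_\iota\mathcal O).$$
This is the local index between the two lattices described in the introduction. By (1),
$$h_F(B(A,\beta))-2h_F(A)=\frac{\log p}{[K:\mathbb Q]}\sum_\iota\delta_\iota(\beta).$$
Fix $\iota$, extend it to $\overline{\mathbb Q}$, and write $\delta=\delta_\iota$. It suffices to show that the average of $\delta$ on $\Sigma$ is at least $1/(8g^2)$.

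*Setup.* Put $T=\Lambda\otimes\mathbb Z_p=T_pA$. Let $\mathcal G^0$ be the $p$-divisible group of the formal group of the semi-abelian model at $\iota$. It has dimension $g$, and $T_p\mathcal G^0$ is a direct summand of the $\mathbb Z_p$-module $T$. Choose a complement $T'$ and put
$$\mathcal G=\mathcal G^0_{\mathcal O}\times(T'\otimes\mathbb Q_p/\mathbb Z_p).$$
This group has height $2g$, dimension $g$ and Tate module $T$, whether or not $A$ has good reduction.

Let $\theta:T\otimes\mathcal O\to\omega:=\omega_{\mathcal G^\vee}\cong\mathcal O^g$ be its Hodge–Tate map. The kernel $F$ is a direct summand of rank $g$. Tate's decomposition for $\mathcal G^0$ identifies $F\otimes\mathbb C_p$ with $\operatorname{Lie}\mathcal G^0\otimes\mathbb C_p(1)$. So $F\otimes\mathbb C_p$ is the first summand of the Hodge–Tate decomposition
$$T_pA\otimes\mathbb C_p\cong\mathbb C_p(1)^g\oplus\mathbb C_p^g.$$

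Consider the natural surjection
$$\rho:\operatorname{End}(T)\otimes\mathcal O\to W:=\operatorname{Hom}_{\mathcal O}(F,(T\otimes\mathcal O)/F).$$
It induces an $\mathbb F_p$-linear map $\bar\rho:\operatorname{End}(\Lambda/p\Lambda)\to W/\mathfrak mW$.

*Step 1: $\delta(\beta)\ge0$ for all $\beta$, and $\delta(\beta)\ge\frac12$ if $\bar\rho(\beta)\ne0$.*

Let $G$ be the schematic closure of the graph of $\beta$ in $\mathcal G[p]^2$. Its identity component is the closure of the part of the graph lying in the formal group. The same is true of $\mathcal K_\beta\otimes_\iota\mathcal O$. Hence
$$\deg G=g-\delta(\beta),\qquad\deg G^\vee=g+\delta(\beta).$$
Let $q_1,q_2:G\to\mathcal G[p]$ be the projections. Since $q_1$ is an isomorphism on generic fibres, (G) gives $\delta(\beta)\ge0$.

Identify $G(\mathcal O)$ with $T/pT$ through $q_1$, and let $\theta_G:T\otimes\mathcal O\to\omega_{G^\vee}$ be the linearized Hodge–Tate map. Lift $\beta$ to $\tilde\beta\in\operatorname{End}T$. By functoriality, the maps $q_{i*}:\omega_{G^\vee}\to\omega/p\omega$ satisfy
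$$q_{1*}\theta_G=\theta,\qquad q_{2*}\theta_G=\theta\tilde\beta\pmod p.$$
Put $\varepsilon=1/(p-1)$. By (G), the cokernel of $q_{1*}$ has length at most $g\varepsilon$. So its kernel has length at most $\delta(\beta)+g\varepsilon$. For $\xi\in F$, the element $\theta_G(\xi)$ lies in this kernel. Applying $q_{2*}$ gives
$$p^{\delta(\beta)+g\varepsilon}\,\theta(\tilde\beta\xi)\in p\omega.\tag{7}$$

Suppose $\bar\rho(\beta)\ne0$. Then some $\xi\in F$ has $\theta(\tilde\beta\xi)\notin\mathfrak m\operatorname{im}\theta$. Since $\operatorname{im}\theta\supset p^\varepsilon\omega$, this vector is not divisible in $\omega$ by any element of valuation greater than $\varepsilon$. Now (7) gives
$$\delta(\beta)\ge1-(g+1)\varepsilon\ge\tfrac12.$$

*Step 2: $\bar\rho$ is nonzero on the image of $N$.*

Let $e$ be the orthogonal projector of $\operatorname{End}\Lambda_{\mathbb Q}$ onto $N_{\mathbb Q}$. It is a Hodge class. Because $p\nmid\operatorname{disc}N$, it maps $\operatorname{End}T$ onto $N\otimes\mathbb Z_p$.

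The space $\operatorname{End}(T)\otimes\mathbb C_p$ has three Hodge–Tate summands, of weights $-1,0,1$. The map $\rho\otimes\mathbb C_p$ is the projection onto one of the two summands of nonzero weight. The Hodge numbers $h^{1,-1}$ and $h^{-1,1}$ of $N_{\mathbb Q}$ are equal and nonzero. So by (B), $e$ preserves all three summands and is nonzero on both summands of nonzero weight.

Thus $e$ induces a nonzero idempotent on $W$. Its image $\rho(N\otimes\mathcal O)$ is a nonzero direct summand of a finite free module. It is therefore not contained in $\mathfrak mW$.

*Step 3: averaging.*

Choose $\beta_1,\dots,\beta_s\in\Sigma$ spanning the image of $N$, with $s\le4g^2$. For each $\gamma\in\overline\Gamma$, the elements $\gamma\beta_i\gamma^{-1}$ also span this image. By Step 2, at least one of them lies outside $\ker\bar\rho$. Averaging over $\gamma$ shows that a proportion at least $1/s$ of $\Sigma$ lies outside $\ker\bar\rho$. Step 1 finishes the proof. ∎

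## 5. Subvarieties of moduli space and their monodromy

Let $X/\mathbb Q$ be the fine moduli scheme of principally polarized abelian varieties of dimension $g$ with full level $3$ structure. Let $\mathcal A\to X$ be the universal family, with fibres $A_z$ and lattices $\Lambda_z$. Fix a locally closed embedding $X\subset\mathbb P^n_{\mathbb Q}$.

A *subvariety* $Z\subset X$ means a closed reduced subscheme that is irreducible over $\mathbb Q$. Its degree $\Delta$ is the degree of its projective closure $\overline Z$, counting all geometric components.

**Lemma 7.** Suppose $d=\dim Z\ge1$. There are linear forms $\ell_0,\dots,\ell_d$ with integer coefficients in $[0,\Delta]$, and a nonzero $f\in\mathbb Q[t_1,\dots,t_d]$ of degree $\ll\Delta^2$, with the following properties.

* The map $\pi=[\ell_0:\dots:\ell_d]:\overline Z\to\mathbb P^d$ is finite of degree $\Delta$.
* For $\Omega=\{f\ne0\}\subset\mathbb A^d$, the set $Z^\circ=\pi^{-1}(\Omega)$ lies in $X$ and is étale over $\Omega$.

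*Proof.* Choose $\ell_i$ so that it does not vanish identically on any geometric component of $\overline Z\cap\{\ell_0=\dots=\ell_{i-1}=0\}$. By Bézout there are at most $\Delta$ such components. A union of at most $\Delta$ hyperplanes cannot contain $\{0,\dots,\Delta\}^{n+1}$, so the coefficients can be chosen as stated. This gives the first property.

Choose a rational linear form $\ell$ such that $\ell/\ell_0$ generates $\mathbb Q(Z)$ over $\mathbb Q(t)$. Its minimal polynomial is monic of total degree $\Delta$. Its discriminant $f_1$ has degree at most $\Delta^2$. Where $f_1\ne0$, the hypersurface defined by this polynomial is étale over $\mathbb A^d$, hence normal. The finite birational map from $\overline Z$ to the hypersurface is an isomorphism there.

The boundary $\overline X\setminus X$ is cut out by fixed forms, and one of them does not vanish on $Z$. The image under $\pi$ of its zero locus on $\overline Z$ is a hypersurface of degree $\ll\Delta$. Let $f_2$ be its affine equation, and take $f=f_1f_2$. ∎

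Fix these data for each $Z$. For $z\in Z^\circ(\overline{\mathbb Q})$ we have
$$h(\pi(z))\le h(z)+\log((n+1)\Delta),\qquad h(z)\le h(\pi(z))+O_Z(1).\tag{8}$$
Let $S$ be a connected component of $Z^\circ(\mathbb C)$. For $x\in S$, let $\Gamma\subset\operatorname{Sp}(\Lambda_x)$ be the monodromy group of $S$.

**Lemma 8.** In a suitable basis of $\Lambda_x$, the group $\Gamma$ has a symmetric generating set whose matrix entries have absolute value at most $\exp(C\Delta^5)$, with $C=C(g)$.

*Proof.* We first make choices that depend only on $X$. By semialgebraic triangulation, $X(\mathbb C)$ has a finite cover by simply connected open semialgebraic sets $U_a$. Trivialize the local system $\Lambda$ on each. The overlaps have finitely many components, so the transition matrices form a finite set $\mathcal T$. Fix finitely many real-valued bihomogeneous polynomials $R(z,\bar z)$ whose signs determine membership in the $U_a$.

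By Zariski's theorem, a general complex affine line $l$ gives a surjection $\pi_1(l\cap\Omega(\mathbb C))\to\pi_1(\Omega(\mathbb C))$. The set $l\cap\Omega(\mathbb C)$ is a plane with $\ll\Delta^2$ punctures. Its fundamental group is carried by a connected graph with $\ll\Delta^2$ straight edges: take a large rectangle with parallel rungs separating the punctures.

The preimage of this graph in $S$ is connected and has $\ll\Delta^3$ edges. Its fundamental group surjects onto $\pi_1(S)$. After moving the base point to a vertex, $\pi_1(S)$ is therefore generated by loops of $\ll\Delta^3$ edges. It remains to show that transport along one edge is a product of $\ll\Delta^2$ elements of $\mathcal T$.

Write the edge as $z(s)$ for $0\le s\le1$, with $\ell_0(z(s))=1$ and $\pi(z(s))$ affine-linear in $s$. Then $z(s)$ is an algebraic vector function with at most $\Delta$ branches. Each branch is $O(1+|s|)$ on $\mathbb C$, because the $\ell_i$ have no common zero on $\overline Z$.

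Thus $R(z(s),\overline{z(\bar s)})$ is an algebraic function with at most $\Delta^2$ branches, each $O((1+|s|)^{\deg R})$. Unless it vanishes identically, the product of its branches is a nonzero polynomial of degree at most $\Delta^2\deg R$. It then has $\ll\Delta^2$ zeros on the edge.

The edge therefore splits into $\ll\Delta^2$ points and intervals, each contained in a single $U_a$. This proves the claim. ∎

**Lemma 9.** Let $\alpha\in\operatorname{End}A_x$ have infinite orbit under conjugation by $\Gamma$. Let $N\subset\operatorname{End}\Lambda_x$ be the $\mathbb Z$-span of this orbit. For every $z\in S$, the parallel transport $N_z$ spans a rational sub-Hodge structure that is not purely of type $(0,0)$. Moreover,
$$\log\operatorname{disc}N_z=\log\operatorname{disc}N\ll\Delta^5+\log\|\alpha\|.$$

*Proof.* Let $\mathcal R\subset\operatorname{End}(\operatorname{End}\Lambda_x)$ be the ring spanned by the operators $\operatorname{Ad}\gamma$ for $\gamma\in\Gamma$. By (D), $\mathcal R_{\mathbb Q}$ equals its bicommutant, and its commutant is a sub-Hodge structure. So $\mathcal R_{\mathbb Q}$ is a sub-Hodge structure.

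Evaluation at $\alpha$ is a morphism of Hodge structures, and it maps $\mathcal R$ onto $N$. Thus $N_{\mathbb Q}$ is a sub-Hodge structure at $x$. If it had type $(0,0)$, the invariant form would be positive definite on $N$, and the orbit of $\alpha$ would be finite.

The orthogonal projector onto $N_{\mathbb Q}$ is $\Gamma$-invariant and is a Hodge class at $x$. By (D), it is a Hodge class everywhere. The Hodge numbers of its image are constant by continuity. The discriminant is constant because the polarization is flat.

The algebra $\mathcal R_{\mathbb Q}$ has dimension at most $16g^4$. It therefore has a basis $\operatorname{Ad}\gamma_i$, where the $\gamma_i$ are words of length at most $16g^4$ in the generators of Lemma 8. The Gram entries of this basis are $\operatorname{tr}\operatorname{Ad}(\gamma_i\gamma_j^{-1})$. By (3), $\log\operatorname{covol}\mathcal R\ll\Delta^5$.

Evaluation at $\alpha$ has operator norm at most $\|\alpha\|$. Its kernel in $\mathcal R$ has covolume at least $1$, again by (3). Hence
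$$\operatorname{covol}N\le\|\alpha\|^{\operatorname{rank}N}\operatorname{covol}\mathcal R.\qquad∎$$

## 6. Generic points have no extra endomorphisms

Call $x\in Z^\circ(\overline{\mathbb Q})$ **unexceptional** if every element of $\operatorname{End}A_x$ has finite orbit under the monodromy group of the component containing $x$.

**Lemma 10.** Let $x,x'$ be unexceptional points on the same component $S$. Parallel transport along a path from $x$ to $x'$ carries $\operatorname{End}A_x$ onto $\operatorname{End}A_{x'}$.

*Proof.* An element of $\operatorname{End}A_x$ becomes invariant on a finite étale cover of $S$. By (D), its transport is an integral Hodge class, hence an endomorphism of $A_{x'}$. The reverse path gives the other inclusion. ∎

**Proposition 11.** There is $\kappa=\kappa(g)$ with the following property. Let $Z\subset X$ be a subvariety of positive dimension and degree $\Delta$. Let $x\in Z^\circ(\overline{\mathbb Q})$ and $M\ge2$ satisfy
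$$\Delta\le M,\qquad h(x)\le\log M,\qquad\log\operatorname{disc}(A_x)\le M.\tag{9}$$
If $u=\pi(x)$ is $M^\kappa$-generic, then $x$ is unexceptional.

*Proof.* Suppose that $x$ is not unexceptional, and let $S$ be its component.

*Choice of an endomorphism and a prime.* The lattice $\operatorname{End}A_x$ has covolume at most $e^{M/2}$, and its nonzero vectors have norm at least $1$. By Minkowski's second theorem, it is spanned over $\mathbb Q$ by elements $\alpha$ with $\log\|\alpha\|\ll M$. One of these has infinite orbit. The lattice $N$ attached to it by Lemma 9 satisfies $\log\operatorname{disc}N\ll M^5$.

Let $\lambda$ be a large constant depending only on $g$, to be fixed below. For large $\lambda$, the product of the primes in $(M^\lambda,2M^\lambda]$ is at least $\exp(M^\lambda/2)$, which exceeds $\operatorname{disc}N$. So this interval contains a prime $p\ge2g+3$ that does not divide $\operatorname{disc}N$.

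*The cover.* Consider the finite étale $Z^\circ$-scheme of endomorphisms of $\mathcal A[p]$. Let $Y$ be its connected component, as a $\mathbb Q$-scheme, containing $y=(x,\alpha\bmod p)$. The degree of $Y\to\Omega$ is
$$m\le\Delta\,p^{4g^2}.$$
The varieties $B(A_z,\beta)$, for $(z,\beta)\in Y$, form an abelian scheme $\mathcal B/Y$.

Zarhin's trick gives a principal polarization on the generic fibre of $(\mathcal B\times\mathcal B^\vee)^4$. It extends over the normal scheme $Y$ [FC, I.2.7]. We obtain a morphism $\psi$ from $Y$ to the coarse moduli space in dimension $16g$, whose projective embedding is fixed once and for all. By (F),
$$1+h(\psi(z,\beta))\asymp h^+(B(A_z,\beta)).\tag{10}$$

*Upper bound.* By (1), $h_F(B(A_z,\beta))\le2h_F(A_z)+g\log p$. Together with (2), (8) and (10), this verifies (4) with an integer $k$ depending only on $g$. The bound in (4) depends on $p$ and $Z$, but the constant in Proposition 5 does not depend on that bound.

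By (6), $B(A_x,\alpha\bmod p)\cong A_x^2$, so $h(\psi(y))\ll\log M$. By (8), also $h(u)\ll\log M$.

Choose $\kappa$, in terms of $g$ and $\lambda$, so that $M^\kappa\ge2(k+1)^2m^2$. Proposition 5 with $u'=u$ gives
$$\frac1m\sum_{(z,\beta)\mapsto u}h_F(B(A_z,\beta))\le C_1\log M.\tag{11}$$
Here $C_1$ depends only on $g$, and not on $\lambda$.

*Lower bound.* Let $Y_0$ be the geometric component of $Y$ containing $y$. It covers $S$. Its fibre over an algebraic point $z\in S$ is a monodromy orbit that spans the image of $N_z$ modulo $p$.

By Lemma 9, Proposition 6 applies to this fibre. Since $h_F(A_z)$ is bounded below, the average of $h_F(B(A_z,\beta))$ on the fibre is at least
$$\frac{\log p}{8g^2}-C_2,\qquad C_2=C_2(g).$$
The same bound therefore holds on the fibre of $Y_0$ over every point of $\Omega(\overline{\mathbb Q})$. The other geometric components of $Y$ are Galois conjugates of $Y_0$, so the bound holds for them too.

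Comparing with (11), we get
$$\frac{\lambda\log M}{8g^2}\le C_1\log M+C_2.$$
Since $M\ge2$, this is false once $\lambda$ is large in terms of $g$. ∎

## 7. Proofs of the main results

### Proof of Theorem 4

Write $A=A_x$ with $x\in X(\overline{\mathbb Q})$. Enlarge $\kappa$ so that $M^\kappa\ge\max(\deg f,8\Delta^2)$ whenever $M\ge\max(2,\Delta)$, where $f$ is as in Lemma 7. Put
$$M_1=\max\bigl(M_0,\ e^{h(x)},\ \log\operatorname{disc}(A)\bigr).$$
Here $M_0\ge\max(2,\deg\overline X)$ depends only on $g$ and is fixed in Step 2.

**Claim.** There is $x'\in X(\overline{\mathbb Q})$ with
$$\log[\mathbb Q(x'):\mathbb Q]\ll\log M_1,\qquad h(x')\ll\log M_1,$$
and an isomorphism $\Lambda_x\cong\Lambda_{x'}$ identifying the endomorphism rings.

*Step 1: descent.* Start with $M=M_1$, and let $Z$ be the component of $X$ containing $x$. Suppose that $\dim Z\ge1$, and that some form over $\mathbb Q$ of degree at most $M^\kappa$ vanishes at $x$ but not on $Z$. Replace $Z$ by a component through $x$ of the resulting hypersurface section, and replace $M$ by $M^{\kappa+1}$.

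The dimension drops, and the inequalities (9) are preserved by Bézout. The process stops after at most $\dim X$ steps, so at the end $\log M\ll\log M_1$.

If the final $Z$ has dimension zero, then $[\mathbb Q(x):\mathbb Q]=\Delta\le M$, and we take $x'=x$.

Otherwise, put $d=\dim Z$. Every rational form of degree at most $M^\kappa$ that vanishes at $x$ vanishes on $Z$. Thus $\ell_0(x)\ne0$, and $u=\pi(x)$ is $M^\kappa$-generic. In particular $f(u)\ne0$, so $x\in Z^\circ$. By Proposition 11, $x$ is unexceptional.

*Step 2: an unexceptional point of small degree.* Apply Proposition 5 to $Z^\circ\to\Omega$, with $\psi$ the inclusion in $\mathbb P^n$. By (8) we may take $k=1$. We obtain $C_3=C_3(g)\ge1$ with the following property: above every $M^\kappa$-generic point $u'$ of height zero, there is a point $x'\in Z^\circ(\overline{\mathbb Q})$ with
$$h(x')\le C_3\log M.$$

Put $M'=M^{C_3}$. By Bertrand's postulate, choose distinct primes $q_1,\dots,q_d$ with
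$$(M')^\kappa+2<q_i\ll(M')^\kappa.$$
Take $u'=(\zeta_{q_1},\dots,\zeta_{q_d})$, where $\zeta_q$ is a primitive $q$-th root of unity. The fields $\mathbb Q(\zeta_{q_i})$ are linearly disjoint, so $u'$ is $(M')^\kappa$-generic.

The corresponding point $x'$ has degree at most $\Delta\prod q_i$. Hence $\log[\mathbb Q(x'):\mathbb Q]\ll\log M$. By (MW),
$$\log\operatorname{disc}(A_{x'})\le C_4\log M,$$
where $C_4$ depends only on $g$, and not on $M_0$. Fix $M_0$ so that $C_4\log M\le M$ for all $M\ge M_0$.

Then $x'$ and all its Galois conjugates satisfy the hypotheses of Proposition 11 with parameter $M'$. So they are all unexceptional. Since $Z$ is irreducible over $\mathbb Q$, we may replace $x'$ by a conjugate on the same geometric component as $x$. Lemma 10 proves the Claim.

*Step 3: conclusion.* By the Claim and (MW),
$$\log\operatorname{disc}(A)=\log\operatorname{disc}(A_{x'})\ll\log M_1\ll1+h(x)+\log\bigl(1+\log\operatorname{disc}(A)\bigr).$$
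The last term can be absorbed into the left side, giving $\log\operatorname{disc}(A)\ll1+h(x)$. Therefore
$$\log M_1\ll1+h(x)\ll h^+(A).$$
The Claim now gives Theorem 4, with $A_0=A_{x'}$ and $K_0=\mathbb Q(x')$. ∎

### Proof of Theorem 1

(a) For principally polarized $A$, this was shown in Step 3. In general, put $P=(A\times A^\vee)^4$. It admits a principal polarization, and $h^+(P)\le8h^+(A)$. Under the trace form, $\operatorname{End}A$ is an orthogonal direct summand of $\operatorname{End}P$. Hence $\operatorname{disc}(A)$ divides $\operatorname{disc}(P)$, and (a) follows.

(b) Apply Theorem 4 to
$$P=(A\times A'\times A^\vee\times A'^\vee)^4,$$
obtaining $P_0$ over $K_0$. Transport to $P_0$ the idempotents that define one factor $A$ and one factor $A'$. They define direct factors $A_1$ and $A_1'$ of $P_0$.

The lattice isomorphism identifies $\operatorname{Hom}(A,A')$ with $\operatorname{Hom}(A_1,A_1')$. It preserves isogenies and their degrees, since these degrees are indices of homology lattices.

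All endomorphisms of $P_0$ are defined over an extension of $K_0$ of degree $\ll1$ [Si]. So $A_1$ and $A_1'$ are defined over that extension. Additivity and the lower bound in (F) give $h^+(A_1)\ll h^+(P_0)$. The isogeny estimate in (MW), applied to $A_1$ and $A_1'$, proves (b). ∎

### Proof of Corollary 2

Fix a member $A$ of height at most $H$, if there is one. By Theorem 1(b), every other such member is $A/G$ for a finite subgroup $G$ with $\log\#G\ll H$. A subgroup of order $j$ is generated by $2g$ points of $A[j]$, so there are at most $j^{4g^2}$ of them. Summing over $j$ gives the bound. ∎

### Proof of Corollary 3

Let $E$ be the centre of a simple factor of $\operatorname{End}A\otimes\mathbb Q$. We first show that
$$|d_E|\le\operatorname{disc}(A).\tag{12}$$
Enlarge $\operatorname{End}A$ to a maximal order, which does not increase the discriminant. Let $\mathfrak O$ be its factor with centre $\mathcal O_E$. On this factor, the trace on homology is a positive integer multiple of $\operatorname{Tr}_{E/\mathbb Q}\circ\operatorname{trd}$. So the dual lattice of $\mathfrak O$ contains $\mathfrak d_E^{-1}\mathfrak O$, where $\mathfrak d_E$ is the different. This proves (12).

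Theorem 1(a) and the lower bound for $h_F$ now give $h_F(A)\ge c\log|d_E|-C$.

Finally, let $A$ be CM with $h_F(A)\le H$. Each simple isogeny factor of $A$ is determined up to isogeny by a CM field $E$ of degree at most $2g$ and a CM type of $E$. By (12) and Theorem 1(a), $\log|d_E|\ll H$. The number of fields of bounded degree grows at most polynomially in the discriminant bound [Sc]. Thus $A$ lies in one of at most $e^{CH}$ isogeny classes. Corollary 2 completes the proof. ∎

## References

[AGHM] F. Andreatta, E. Goren, B. Howard, K. Madapusi Pera, *Faltings heights of abelian varieties with complex multiplication*, Ann. of Math. 187 (2018).

[BG] E. Bombieri, W. Gubler, *Heights in Diophantine Geometry*, Cambridge University Press, 2006.

[Bl] D. Blasius, *A p-adic property of Hodge classes on abelian varieties*, in *Motives*, Proc. Sympos. Pure Math. 55, Part 2 (1994).

[Co] P. Colmez, *Sur la hauteur de Faltings des variétés abéliennes à multiplication complexe*, Compositio Math. 111 (1998).

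[De1] P. Deligne, *Théorie de Hodge II*, Publ. Math. IHÉS 40 (1971).

[De2] P. Deligne, *Hodge cycles on abelian varieties*, in Lecture Notes in Math. 900 (1982).

[Fa] G. Faltings, *Endlichkeitssätze für abelsche Varietäten über Zahlkörpern*, Invent. Math. 73 (1983).

[Far1] L. Fargues, *La filtration de Harder–Narasimhan des schémas en groupes finis et plats*, J. reine angew. Math. 645 (2010).

[Far2] L. Fargues, *La filtration canonique des points de torsion des groupes p-divisibles*, Ann. Sci. ÉNS 44 (2011).

[FC] G. Faltings, C.-L. Chai, *Degeneration of Abelian Varieties*, Springer, 1990.

[GR1] É. Gaudron, G. Rémond, *Polarisations et isogénies*, Duke Math. J. 163 (2014).

[GR2] É. Gaudron, G. Rémond, *Nouveaux théorèmes d'isogénie*, Mém. Soc. Math. Fr. 176 (2023).

[KM] M. Kisin, L. Mocz, *Heights in the isogeny class of an abelian variety*, preprint. The main theorem is restated in the introduction of [Li].

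[Li] A. Lin, *Finiteness of heights in isogeny classes of motives with semistable reduction*, arXiv:2510.10403.

[Ma] D. Masser, *Specialization of endomorphism rings of abelian varieties*, Bull. Soc. Math. France 124 (1996).

[Mo] L. Mocz, *A new Northcott property for Faltings height*, arXiv:1709.06098.

[MW1] D. Masser, G. Wüstholz, *Endomorphism estimates for abelian varieties*, Math. Z. 215 (1994).

[MW2] D. Masser, G. Wüstholz, *Factorization estimates for abelian varieties*, Publ. Math. IHÉS 81 (1995).

[NT] Y. Nakkajima, Y. Taguchi, *A generalization of the Chowla–Selberg formula*, J. reine angew. Math. 419 (1991).

[Ra] M. Raynaud, *Hauteurs et isogénies*, Astérisque 127 (1985).

[Sc] W. M. Schmidt, *Number fields of given degree and bounded discriminant*, Astérisque 228 (1995).

[Si] A. Silverberg, *Fields of definition for homomorphisms of abelian varieties*, J. Pure Appl. Algebra 77 (1992).

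[SU] L. Szpiro, E. Ullmo, *Variation de la hauteur de Faltings dans une classe de $\overline{\mathbb Q}$-isogénie de courbe elliptique*, Duke Math. J. 97 (1999).

[YZ] X. Yuan, S.-W. Zhang, *On the averaged Colmez conjecture*, Ann. of Math. 187 (2018).

[Z] S.-W. Zhang, *Positive line bundles on arithmetic varieties*, J. Amer. Math. Soc. 8 (1995).

[Zh] R. Zhao, *Towards the Colmez Conjecture*, arXiv preprint, May 2025.
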